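\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\s}[1]{\mathcal{#1}}
\newcommand{\homeo}{\operatorname{Homeo}}
\newcommand{\Axn}{\operatorname{Act}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\intr}{\operatorname{int}}

\title{The Hilbert cube has no generic homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A compact metric space has a generic homeomorphism if one conjugacy class is comeager in its homeomorphism group. Cantor space has one, and so do several one-dimensional continua. In 2001, Glasner and Weiss showed that the Hilbert cube passes the obvious test: its homeomorphism group has a dense conjugacy class. So does the orientation preserving group of an even-dimensional sphere. Whether these groups have a comeager class has, as far as we know, remained open, even for $S^2$.

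We show that they do not. For the Hilbert cube, for every compact manifold of dimension at least $2$, and for the Menger curve, every conjugacy class is meager. More is true: a fixed dynamical system on a locally connected compactum factors onto only a meager set of homeomorphisms of these spaces. The same holds for a $\sigma$-compact family of systems. So, for instance, a generic homeomorphism of a closed surface is not conjugate to any H\"older homeomorphism.

The method has a parallel in Thornton's work on topological weak containment, which compares flows by the local patterns of their closed covers. Realizing a given pattern is an open condition, and it passes from a factor to an extension. On the Hilbert cube these patterns are the same for all generic homeomorphisms. But if we pin two sets of the cover in place and let the others vary, we get a sequence of integers with the same two properties. Local connectedness keeps these integers finite for each system, while small perturbations near a horseshoe make them as large as we please. A generic homeomorphism therefore outgrows any system named in advance.

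\subsection{Background}

A Polish group has the Rokhlin property if it has a dense conjugacy class, and the strong Rokhlin property if it has a comeager one. See \cite{GWsurvey} for a survey. Glasner and Weiss proved the Rokhlin property for the homeomorphism groups of Cantor space and of the Hilbert cube $Q$, and for $\homeo_+(S^{2d})$ \cite{GW}. For Cantor space, Kechris and Rosendal upgraded this to the strong Rokhlin property \cite{KR}, Akin, Glasner, and Weiss described the generic homeomorphism \cite{AGW}, and Kwiatkowska found generic actions of finitely generated free groups \cite{Kwiatkowska}.

Some connected spaces also have generic homeomorphisms. Examples include the interval, if we preserve orientation \cite{Hjorth, KR}, and the universal Wa\.zewski dendrite \cite{Duchesne}. Recently, Malicki characterized the strong Rokhlin property for homeomorphism groups by an amalgamation condition and verified it for the Cantor fan and the Lelek fan \cite{Malicki}. The closest negative result we know is Hochman's theorem that $\Z^d$ has no generic Cantor action for $d\geq 2$ \cite{Hochman}; see \cite{DMT} for later developments. His obstruction comes from multidimensional shifts of finite type, and has no counterpart for a single map.

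A great deal is known about generic dynamics on manifolds of dimension at least $2$. Yano showed that horseshoes can be created by small perturbations and that the entropy is generically infinite \cite{Yano}. Akin, Hurley, and Kennedy gave a detailed picture of the attractors and chain recurrence \cite{AHK}. These results list features that almost all homeomorphisms share. To rule out a comeager class, we need a feature on which they keep disagreeing.

A related notion appears in \cite{Thornton}. There, a flow weakly contains another if it realizes all the local patterns of the other's closed covers. Thornton shows that a flow weakly contains everything in the closure of its conjugacy class, because patterns persist under perturbation. He proves the converse for Cantor space and uses it to study generic Cantor actions. We state our invariants in that paper's language of patterns of closed covers. What differs is the pinning, the upper bound from local connectedness, and the perturbation that defeats this bound.

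Two ingredients are borrowed. The construction of horseshoes adapts the standard one from \cite{Yano} to our axioms. And the final category argument, in which an invariant outgrows every prescribed sequence, follows the pattern of Kaloshin's theorem on periodic points of diffeomorphisms \cite{Kaloshin}.

\subsection{Statement of results}

Our main theorem covers three families of groups.

\begin{thm}\label{thm:main}
Suppose that one of the following holds.
\begin{enumerate}
    \item $X$ is a compact topological manifold of dimension $d\geq 2$, possibly with boundary, and $G$ is a closed subgroup of $\homeo(X)$ containing every homeomorphism with compact support in an interior chart homeomorphic to $\R^d$.
    \item $X$ is a compact Hilbert cube manifold, such as $Q$, and $G=\homeo(X)$.
    \item $X$ is the Menger curve and $G=\homeo(X)$.
\end{enumerate}
Then every conjugacy class of $G$ is meager in $G$.
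\end{thm}

Case (1) includes the full group, the orientation preserving group, and the group fixing the boundary pointwise. The interval shows that we can't allow $d=1$.

In Section \ref{sec:flexible} we isolate what these groups have in common and call it flexibility. Theorem \ref{thm:main} then follows from a stronger statement about factors.

\begin{thm}\label{thm:factors}
Let $G\leq \homeo(X)$ be flexible. Let $Y$ be a locally connected compact metric space, and let $\s F\subseteq C(Y,Y)$ be $\sigma$-compact. Then
\[\{g\in G: g\mbox{ is a factor of some }F\in \s F\}\]
is meager in $G$.
\end{thm}

The invariants behind this are the splitting numbers $s_n(g;A,B)$ of Definition \ref{dfn:splitting}. Here $A$ is an open set whose closure lies in the interior of a closed set $B$, and we call $(A,B)$ a frame. The splitting number counts how many closed pieces $B\cap g^{-n}B$ can be broken into, if each piece has to meet $A\cap g^{-n}A$.

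\begin{thm}\label{thm:growth}
Let $G\leq\homeo(X)$ be flexible, and let $(a_n)$ be any sequence of integers. For a comeager set of $g\in G$, there is a frame $(A,B)$ so that $s_n(g;A,B)>a_n$ for infinitely many $n$.
\end{thm}

We record three consequences. Infinite entropy already shows that a generic homeomorphism of a manifold of dimension at least $2$ is not conjugate to a Lipschitz one. Entropy cannot do the same for H\"older maps, whose entropy may be infinite \cite{dFHT}.

\begin{cor}\label{cor:holder}
Let $G\leq\homeo(X)$ be flexible, and fix a locally connected compact metric space $Y$ together with its metric. A generic $g\in G$ is not a factor of any H\"older map $Y\to Y$. In particular, a generic homeomorphism of a closed Riemannian manifold of dimension at least $2$ is not conjugate to a H\"older homeomorphism.
\end{cor}

Next, Kwiatkowska's theorem has no analogue on these spaces. Write $\Axn(\Gamma,X)$ for the Polish space of actions of a countable group $\Gamma$ on $X$.

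\begin{cor}\label{cor:free}
If $\homeo(X)$ is flexible and $\Gamma$ is a free product $\Delta*\Z$ with $\Delta$ countable, then every conjugacy class in $\Axn(\Gamma,X)$ is meager.
\end{cor}

Lastly, on the Hilbert cube, weak containment and containment are generically far apart.

\begin{cor}\label{cor:cube}
A generic $g\in\homeo(Q)$ weakly contains every homeomorphism of $Q$, but it factors onto only a meager set of them. Every Baire measurable conjugacy invariant function $\homeo(Q)\to\R$ is constant on a comeager set, and that set meets uncountably many conjugacy classes.
\end{cor}

\subsection{Notation}

The letters $X$ and $Y$ denote nonempty compact metric spaces. We give $C(X,X)$ and $\homeo(X)$ the topology of the metric $d(f,g)=\sup_x d(f(x),g(x))$. Closed subgroups of $\homeo(X)$ are Polish groups. We write $fg$ for $f\circ g$.

A homeomorphism is supported in $U$ if it is the identity outside $U$. For a group $G\leq \homeo(X)$ and an open set $U$, let $G_U$ be the subgroup of elements supported in $U$. We say that $g:X\to X$ is a factor of $F:Y\to Y$ if there is a continuous surjection $\pi:Y\to X$ with $\pi F=g\pi$.

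We use some standard facts about a locally connected compact metric space. Components of open sets are open, and connected open sets are arcwise connected. So if $U$ is connected and open, any finite set or arc in $U$ lies in a connected open set whose closure is contained in $U$.

\section{Definitions}

\subsection{Pinned local patterns}

The local pattern of a closed cover, over a finite window of times, records which intersections of translates of its members are empty \cite{Thornton}. We only need the window $\{0,n\}$.

\begin{dfn}\label{dfn:splitting}
A \textbf{frame} in $X$ is a pair $(A,B)$ with $A$ open, $B$ closed, and $\overline A\subseteq \intr B$. For $g\in C(X,X)$ and $n,r\geq1$, an \textbf{$n$-splitting of size $r$} for $g$ and $(A,B)$ is a closed cover $(C_0,C_1,\dots,C_r)$ of $X$ so that
\begin{enumerate}
    \item[(S1)] $C_1,\dots,C_r$ are pairwise disjoint,
    \item[(S2)] $C_0\cap B\cap g^{-n}B=\emptyset$, and
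    \item[(S3)] $C_j\cap A\cap g^{-n}A\neq\emptyset$ for $1\leq j\leq r$.
\end{enumerate}
The \textbf{splitting number} $s_n(g;A,B)$ is the supremum of the sizes of the $n$-splittings, or $0$ if there are none.
\end{dfn}

These are conditions on the local pattern of $(A,B,C_0,\dots,C_r)$. In weak containment all the sets would be free to move, whereas here $A$ and $B$ stay put. The two basic properties of patterns survive the pinning.

\begin{prop}\label{prop:basic}
Fix a frame $(A,B)$ in $X$ and $n,r\geq 1$.
\begin{enumerate}
    \item The set $\{g\in C(X,X): s_n(g;A,B)\geq r\}$ is open.
    \item If $\pi$ is a factor map from $F$ onto $g$, then $(\pi\inv A,\pi\inv B)$ is a frame and
    \[s_n(g;A,B)\leq s_n(F;\pi\inv A,\pi\inv B).\]
    \item If $B\cap g^{-n}B$ is partitioned into $r$ closed sets that each meet $A\cap g^{-n}A$, then $s_n(g;A,B)\geq r$.
\end{enumerate}
\end{prop}
\begin{proof}
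For (1), fix a splitting for $g$. Condition (S2) says that $g^n$ maps the compact set $C_0\cap B$ into the open set $X\setminus B$. Condition (S3) says that $g^n$ maps some point of $C_j\cap A$ into the open set $A$. So the same cover is a splitting for every map close enough to $g$.

For (2), we have $\overline{\pi\inv A}\subseteq\pi\inv\overline A\subseteq\pi\inv(\intr B)\subseteq \intr(\pi\inv B)$. The preimage of a splitting is a splitting, where (S3) uses that $\pi$ is onto.

For (3), let $C_1,\dots,C_r$ be pairwise disjoint closed neighborhoods of the pieces, and let $C_0$ be the complement of the union of their interiors.
\end{proof}

On Cantor space, every nonzero splitting number is infinite, so these numbers say very little. On a locally connected space they are finite, with a bound that is uniform over large families of maps.

\begin{prop}\label{prop:bound}
Suppose $Y$ is locally connected and $\s F\subseteq C(Y,Y)$ is $\sigma$-compact. There is a sequence of integers $(a_n)$ so that, for every $F\in\s F$ and every frame $(A,B)$ in $Y$,
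\[s_n(F;A,B)\leq a_n\quad\mbox{for all large enough }n.\]
\end{prop}
\begin{proof}
Write $\s F$ as an increasing union of compact sets $\s F_n$. The family $\{F^n:F\in\s F_n\}$ is compact, hence equicontinuous. By local connectedness, $Y$ has a finite cover $\s K_n$ by connected sets so that
\[\diam K<1/n\quad\mbox{and}\quad \diam F^n(K)<1/n\qquad\mbox{for all }K\in \s K_n,\ F\in \s F_n.\]
Set $a_n=|\s K_n|$.

Fix $F$ and $(A,B)$. Take $n$ so large that $F\in\s F_n$ and the $1/n$-neighborhood of $A$ lies in $B$. Given an $n$-splitting $(C_0,\dots,C_r)$, choose for each $j\geq1$ a set $K_j\in \s K_n$ that meets $C_j\cap A\cap F^{-n}A$. Then $K_j\subseteq B\cap F^{-n}B$, so $K_j$ misses $C_0$. Since $K_j$ is connected and $C_1,\dots,C_r$ are disjoint closed sets, $K_j\subseteq C_j$. Thus the $K_j$ are distinct, and $r\leq a_n$.
\end{proof}

\subsection{Flexible groups}\label{sec:flexible}

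Our perturbations are built from homeomorphisms that squeeze a small compact set into a prescribed open set.

\begin{dfn}
Let $G$ be a closed subgroup of $\homeo(X)$ and let $U$ be open. A compact set $K\subseteq U$ is \textbf{$U$-compressible} if, for every nonempty open $O\subseteq U$, there is $h\in G_U$ with $h(K)\subseteq O$.

We say $G$ is \textbf{flexible} if there is a dense open $G$-invariant set $X^\circ\subseteq X$ so that:
\begin{enumerate}
    \item[(F0)] Every point of $X$ has arbitrarily small open neighborhoods $U$ with $U\cap X^\circ$ connected.
    \item[(F1)] If $U\subseteq X^\circ$ is connected and open and $x\in U$, then $U\setminus\{x\}$ is nonempty and connected.
    \item[(F2)] If $U\subseteq X^\circ$ is connected and open, then every point of $U$ has a $U$-compressible neighborhood.
\end{enumerate}
\end{dfn}

The set $X^\circ$ is only there to accommodate manifolds with boundary. Since $X^\circ$ is dense, (F0) implies that $X$ is locally connected. By (F1), $X$ has no isolated points, and a connected open subset of $X^\circ$ stays connected when we remove finitely many points. It is (F1) that fails for intervals and dendrites.

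\begin{lem}\label{lem:points}
Suppose $G$ is flexible and $U\subseteq X^\circ$ is connected and open. For any distinct $x_1,\dots,x_r\in U$ and any nonempty open $O_1,\dots,O_r\subseteq U$, there is $h\in G_U$ with $h(x_i)\in O_i$ for all $i$.
\end{lem}
\begin{proof}
Move the points one at a time. At step $i$, let $S$ be the set of current positions of the other $r-1$ points. Then $U\setminus S$ is connected and $O_i\setminus S$ is nonempty. By (F2), some element of $G_{U\setminus S}$ takes the $i$th point into $O_i$, and it fixes $S$.
\end{proof}

\subsection{Examples}

We will use the following classical facts. A space is strongly locally homogeneous if it has a basis of open sets $V$ so that the homeomorphisms supported in $V$ act transitively on $V$. A closed set $C$ is non-locally-separating if $U\setminus C$ is nonempty and connected for every nonempty connected open set $U$.

\begin{enumerate}
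    \item[(a)] The Hilbert cube is homogeneous, strongly locally homogeneous, and homeomorphic to its own cone \cite{vanMill}.
    \item[(b)] The Menger curve $\mu$ is the unique one-dimensional locally connected continuum with no local cut points and no nonempty planar open subset. It is homogeneous and strongly locally homogeneous \cite{Anderson1, Anderson2, Bestvina}.
    \item[(c)] The Menger curve contains a non-locally-separating Cantor set. Every homeomorphism between closed non-locally-separating subsets of two Menger curves extends to a homeomorphism between the curves \cite{MOT, Bestvina}.
\end{enumerate}

\begin{prop}\label{prop:examples}
All the groups in Theorem \ref{thm:main} are flexible.
\end{prop}
\begin{proof}
Let $X^\circ$ be the interior of the manifold in case (1), and let $X^\circ=X$ otherwise. Then (F0) is clear.

For (F1), it is enough that $x$ has arbitrarily small neighborhoods $V$ with $V\setminus\{x\}$ nonempty and connected. Indeed, a separation of $U\setminus\{x\}$ would have $V\setminus\{x\}$ on one side, and adding $x$ to that side would separate $U$.

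For (F2), let $U\subseteq X^\circ$ be connected and open. In all three cases the orbits of $G_U$ in $U$ are open, so $G_U$ is transitive on $U$. It is therefore enough to show that every $x\in X^\circ$ is \emph{shrinkable}: for each open $U\ni x$, there is a compact neighborhood $K\subseteq U$ of $x$ that elements of $G_U$ map into arbitrarily small neighborhoods of $x$.

In cases (1) and (2), each $x\in X^\circ$ has a neighborhood that is an open cone with vertex $x$ over $S^{d-1}$ or over $Q$. Here we use (a) in case (2). The base of the cone is connected, which gives (F1). Radial homeomorphisms show that $x$ is shrinkable.

In case (3), (F1) is part of (b). By homogeneity, we just need one Menger curve with one shrinkable point. Split a non-locally-separating Cantor set in $\mu$ into two disjoint Cantor sets $C^-$ and $C^+$. Take copies $(M_i,C_i^-,C_i^+)$ of $(\mu,C^-,C^+)$ for $i\geq0$, and glue $C_i^+$ to $C_{i+1}^-$, using the same homeomorphism for each $i$. Let $M$ be the one-point compactification, with new point $\infty$. Set
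\[T_j=\{\infty\}\cup\bigcup_{i\geq j}M_i,\]
and let $\sigma:T_0\to T_1$ be the shift.

Both $M$ and $M_j\cup M_{j+1}$ are locally connected continua with no nonempty planar open subset. They are one-dimensional by the countable sum theorem. They have no local cut points, by the criterion above: at a gluing point, connected punctured neighborhoods on the two sides share points of the Cantor set, and at $\infty$ the sets $T_j\setminus\{\infty\}$ are connected. So they are Menger curves by (b).

The set $C_j^-\cup C_{j+1}^+$ is non-locally-separating in $M_j\cup M_{j+1}$, since this is a local property and each of its points has a neighborhood inside a single copy of $\mu$. By (c), there is a homeomorphism $h:M_j\to M_j\cup M_{j+1}$ that is the identity on $C_j^-$ and agrees with $\sigma$ on $C_j^+$. Extend $h$ by the identity on the $M_i$ with $i<j$, and by $\sigma$ on $T_{j+1}$. Then $h$ is a homeomorphism of $M$ supported in $T_j$, and $h^m(T_{j+1})=T_{j+1+m}$. The sets $T_j$ form a neighborhood basis at $\infty$, so $\infty$ is shrinkable.
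\end{proof}

\section{Folds, horseshoes, and meager classes}

Throughout this section, $G\leq\homeo(X)$ is flexible. We want to make $B\cap g^{-n}B$ fall into many pieces. Looking halfway along the orbit, this means making $g^{q}B$ and $g^{-q}B$ cross in many separate places, where $n=2q$. We first show how to create crossings inside one small open set. Then we use horseshoes to find a small open set where this can be done.

\subsection{Folds}

In the next lemma, think of $O_1$ as lying in $g^qA$ and $O_2$ as missing $g^qB$. Likewise, think of $O_3$ as lying in $g^{-q}A$ and $O_4$ as missing $g^{-q}B$.

\begin{lem}\label{lem:fold}
Let $W\subseteq X^\circ$ be connected and open, let $O_1,O_2,O_3,O_4\subseteq W$ be nonempty open sets, and let $r\geq1$. There are $k\in G_W$ and pairwise disjoint open sets $E_1,\dots,E_r\subseteq W$ so that, for each $j$,
\[\partial E_j\subseteq k(O_2)\cup O_4\quad\mbox{and}\quad E_j\cap k(O_1)\cap O_3\neq\emptyset.\]
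\end{lem}
\begin{proof}
First suppose $r=1$. The idea is to clear out a small set and then push two thin fingers into it from different directions.

By (F2), there is a $W$-compressible set $K$ whose interior $E$ is nonempty. Inverting two compressions, we get $k_1,k_2\in G_W$ with
\[K\subseteq k_1(O_2)\quad\mbox{and}\quad K\subseteq k_2(O_4).\]
Take any arc in $W$, and apply Lemma \ref{lem:points} to its endpoints and one other point on it. This gives an arc in $W$ that runs from a point $u\in k_1(O_1)$, through a point $z\in E$, to a point $v\in k_2(O_3)$. Let $\alpha$ be the subarc from $u$ to $z$, and let $\beta$ be the subarc from $z$ to $v$.

Since $\alpha\cap\beta=\{z\}$ and $z\notin\partial E$, there are connected open sets $\Omega_\alpha,\Omega_\beta\subseteq W$ containing $\alpha$ and $\beta$, respectively, with
\[\Omega_\alpha\cap\Omega_\beta\cap\partial E=\emptyset.\]
The open set $V=E\cap\Omega_\alpha\cap\Omega_\beta$ contains $z$. Choose $h_1\in G_{\Omega_\alpha}$ with $h_1(u)\in V$. Then $V\cap h_1k_1(O_1)$ is a nonempty open subset of $\Omega_\beta$, so we can choose $h_2\in G_{\Omega_\beta}$ taking $v$ into it. Thus
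\[h_2(v)\in E\cap h_1k_1(O_1)\cap h_2k_2(O_3).\]

Now consider $y\in\partial E$, and note that $y\in K$. If $y\notin\Omega_\alpha$, then $y=h_1(y)\in h_1k_1(O_2)$. Otherwise $y\notin\Omega_\beta$, and $y=h_2(y)\in h_2k_2(O_4)$. So
\[\partial E\subseteq h_1k_1(O_2)\cup h_2k_2(O_4).\]
Applying $(h_2k_2)\inv$, we see that $k=(h_2k_2)\inv h_1k_1$ and $E_1=(h_2k_2)\inv(E)$ are as desired.

For general $r$, choose pairwise disjoint nonempty connected open sets $W_1,\dots,W_r$ in $W$. Apply Lemma \ref{lem:points} to $2r$ distinct points, half in $O_1$ and half in $O_2$, to get $l_1\in G_W$ so that $l_1(O_1)$ and $l_1(O_2)$ both meet every $W_j$. Similarly, get $l_2\in G_W$ so that $l_2(O_3)$ and $l_2(O_4)$ both meet every $W_j$. Apply the case $r=1$ in $W_j$ to the sets
\[W_j\cap l_1(O_1),\quad W_j\cap l_1(O_2),\quad W_j\cap l_2(O_3),\quad W_j\cap l_2(O_4).\]
This gives $k_j'\in G_{W_j}$ and $E_j'\subseteq W_j$. With $k'=k_1'\cdots k_r'$, we have
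\[\partial E_j'\subseteq k'l_1(O_2)\cup l_2(O_4)\quad\mbox{and}\quad E_j'\cap k'l_1(O_1)\cap l_2(O_3)\neq\emptyset.\]
Take $k=l_2\inv k'l_1$ and $E_j=l_2\inv(E_j')$.
\end{proof}

\subsection{Horseshoes}

To use Lemma \ref{lem:fold} with arbitrarily small $W$, we need nearby points whose pasts differ and whose futures differ, at a scale that does not depend on $W$. A horseshoe supplies these points for a whole open set of maps.

\begin{dfn}
A \textbf{horseshoe scheme} is a triple $H=(p,N,\varphi)$, where $p\geq1$, $N\subseteq X^\circ$ is compact, $\varphi:X\to\R$ is continuous, and $N$ contains a path from $\{\varphi\leq1\}$ to $\{\varphi\geq4\}$. Let $\s U(H)$ be the set of $g\in G$ so that
\begin{enumerate}
    \item[(H1)] $g^p(N)\subseteq\intr N$, and
    \item[(H2)] for $x\in N$, we have $\varphi(g^px)<1$ if $\varphi(x)\in\{1,4\}$, and $\varphi(g^px)>4$ if $\varphi(x)\in\{2,3\}$.
\end{enumerate}
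The \textbf{legs} of $H$ are the disjoint compact sets
\[L_0=N\cap\varphi\inv[1,2]\quad\mbox{and}\quad L_1=N\cap\varphi\inv[3,4].\]
\end{dfn}

Each condition asks $g^p$ to map a compact set into an open set, so $\s U(H)$ is open. For $g\in\s U(H)$, set
\[\Lambda_g=\bigcap_{j\in\Z}g^{-pj}(L_0\cup L_1).\]
The \textbf{itinerary map} $\iota:\Lambda_g\to\{0,1\}^\Z$ is defined by $g^{pj}x\in L_{\iota(x)_j}$. The set $\Lambda_g$ is compact and $\iota$ is continuous.

\begin{lem}\label{lem:itinerary}
For every $g\in\s U(H)$, the itinerary map is onto.
\end{lem}
\begin{proof}
Call a path in $N$ a crossing if it has one endpoint in $\{\varphi\leq1\}$ and the other in $\{\varphi\geq4\}$. Every crossing has a subpath in $L_0$ joining the levels $1$ and $2$, and a subpath in $L_1$ joining the levels $3$ and $4$. By (H1) and (H2), $g^p$ maps each of these subpaths to a crossing.

By induction on $l$, it follows that for any word $\omega_0\dots\omega_l$, every crossing contains a point $x$ with $g^{pj}x\in L_{\omega_j}$ for $0\leq j\leq l$. There is at least one crossing, and $g$ is invertible. So for $\omega\in\{0,1\}^\Z$, all the compact sets $\bigcap_{|j|\leq l}g^{-pj}(L_{\omega_j})$ are nonempty. Any point in their intersection has itinerary $\omega$.
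\end{proof}

\begin{prop}\label{prop:dense}
The union of the sets $\s U(H)$ is dense in $G$.
\end{prop}
\begin{proof}
Fix $f\in G$ and $\delta>0$. We first find a small set that returns to itself. By (F0) and compactness, $X^\circ$ is covered by finitely many connected open subsets of diameter less than $\delta$. Any $f$-orbit in $X^\circ$ visits one of them twice. So there are such a set $U$ and a point $y\in U$ with a first return time $p\geq1$ to $U$.

Choose a connected open set $W$ containing $y$ and $f^py$ with $\overline W\subseteq U$. Let $K$ be a $W$-compressible neighborhood of $f^py$. Since $f^iy\notin\overline W$ for $0<i<p$, there is a connected open neighborhood $O\subseteq W$ of $y$ with
\[f^p(O)\subseteq K\quad\mbox{and}\quad f^i(O)\cap W=\emptyset\mbox{ for }0<i<p.\]
For any $k\in G_W$, we then have $d(kf,f)<\delta$ and $(kf)^p=kf^p$ on $O$. It remains to choose $N\subseteq O$, $\varphi$, and $k$ so that $kf^p$ satisfies (H1) and (H2).

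Let $\gamma:[0,5]\to O$ be an arc. By the Tietze theorem, there is a continuous $\varphi:X\to\R$ with $\varphi(\gamma(t))=t$. For $t\in\{1,2,3,4\}$, choose pairwise disjoint connected open neighborhoods $U_t\subseteq O$ of $\gamma(t)$, and let $K_t$ be a $U_t$-compressible neighborhood of $\gamma(t)$. The arc meets $\varphi\inv(t)$ only at $\gamma(t)$. So if $\Omega$ is a thin enough connected open neighborhood of the arc, its closure $N$ satisfies
\[N\subseteq O\quad\mbox{and}\quad N\cap\varphi\inv(t)\subseteq K_t\mbox{ for }t\in\{1,2,3,4\}.\]
Then $H=(p,N,\varphi)$ is a horseshoe scheme.

Define $V_1=V_4=\Omega\cap\{\varphi<1\}$ and $V_2=V_3=\Omega\cap\{\varphi>4\}$. These open sets contain $\gamma(0)$ and $\gamma(5)$, respectively. We now make three moves.
\begin{enumerate}
    \item Choose $k_1\in G_W$ with $k_1(K)\subseteq\Omega$. Then $k_1f^p(O)\subseteq\Omega$.
    \item By Lemma \ref{lem:points}, choose $k_2\in G_\Omega$ with $k_2k_1f^p(\gamma(t))\in V_t$ for $t\in\{1,2,3,4\}$. By continuity, $k_2k_1f^p$ maps an open neighborhood $O_t\subseteq U_t$ of $\gamma(t)$ into $V_t$.
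    \item Choose $h_t\in G_{U_t}$ with $h_t(K_t)\subseteq O_t$, and let $h=h_1h_2h_3h_4\in G_O$.
\end{enumerate}
The map $k_2k_1f^ph$ sends $N$ into $\Omega\subseteq\intr N$, and it sends $N\cap\varphi\inv(t)$ into $V_t$. It equals $kf^p$ for
\[k=k_2k_1(f^phf^{-p}).\]
Since $f^phf^{-p}$ is supported in $f^p(O)\subseteq W$, we have $k\in G_W$. Thus $kf\in\s U(H)$.
\end{proof}

\subsection{Growth}

For each horseshoe scheme $H$, fix a frame $(A_H,B_H)$ with
\[L_0\subseteq A_H\quad\mbox{and}\quad L_1\cap B_H=\emptyset.\]
The order of quantifiers in the next proposition is what matters: the frame and the time are chosen before the size of the splitting.

\begin{prop}\label{prop:unbounded}
Let $H=(p,N,\varphi)$ be a horseshoe scheme, $g\in\s U(H)$, and $\delta>0$. For all large enough $m$ and all $r\geq1$, there is $g'\in G$ with $d(g',g)<\delta$ and
\[s_{2pm}(g';A_H,B_H)\geq r.\]
\end{prop}
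\begin{proof}
Write $(A,B)=(A_H,B_H)$. Cover $\Lambda_g$ by finitely many compact subsets, each contained in a connected open subset of $X^\circ$ of diameter less than $\delta$. By Lemma \ref{lem:itinerary}, their images under $\iota$ form a finite closed cover of $\{0,1\}^\Z$, so one of the images has nonempty interior. Thus there are a connected open set $U\subseteq X^\circ$ of diameter less than $\delta$ and an integer $m_0\geq1$ so that $\iota(\Lambda_g\cap U)$ contains a cylinder on the coordinates $|j|<m_0$.

Fix $m\geq m_0$ and $r\geq1$, and set $q=pm$. Choose $x_1,x_2,x_3,x_4\in\Lambda_g\cap U$ with
\[\iota(x_1)_{-m}=0,\quad\iota(x_2)_{-m}=1,\quad\iota(x_3)_m=0,\quad\iota(x_4)_m=1.\]
Each requirement is met by uncountably many nonperiodic sequences in the cylinder, and $g$-orbits are countable. So we can choose the $x_a$ in four different $g$-orbits and with nonperiodic itineraries. Then none of them is periodic, and the finite set
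\[S=\{g^jx_a:1\leq a\leq4,\ 0<|j|\leq q\}\]
contains none of the $x_a$.

Since $U\setminus S$ is connected, there is a connected open set $W$ containing all the $x_a$ with $\overline W\subseteq U\setminus S$. Choose open neighborhoods $O_a\subseteq W$ of $x_a$ so small that
\begin{equation}\label{eq:avoid}
g^j(O_a)\cap W=\emptyset\quad\mbox{for }0<|j|\leq q,
\end{equation}
and so that
\[g^{-q}(O_1)\subseteq A,\quad g^{-q}(O_2)\cap B=\emptyset,\quad g^q(O_3)\subseteq A,\quad g^q(O_4)\cap B=\emptyset.\]
Let $k\in G_W$ and $E_1,\dots,E_r$ be given by Lemma \ref{lem:fold}, and set $g'=kg$. Then $d(g',g)<\delta$.

Suppose $y\in O_a$. By \eqref{eq:avoid}, $k$ fixes $g^jy$ for $0<|j|\leq q$. So, by induction on $j$,
\[(g')^j(y)=g^j(y)\quad\mbox{and}\quad (g')^{-j}(ky)=g^{-j}(y)\qquad\mbox{for }1\leq j\leq q.\]
It follows that
\begin{align*}
k(O_1)&\subseteq(g')^qA, & k(O_2)\cap(g')^qB&=\emptyset,\\
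O_3&\subseteq(g')^{-q}A, & O_4\cap(g')^{-q}B&=\emptyset.
\end{align*}

Let $Z=(g')^qB\cap(g')^{-q}B$. Since $\partial E_j\subseteq k(O_2)\cup O_4$, the set $Z$ misses $\partial E_j$. So $Z\cap E_j$ is relatively clopen in $Z$. Since $E_j$ meets $k(O_1)\cap O_3$, this clopen set meets $(g')^qA\cap(g')^{-q}A$. Hence
\[Z\cap E_1,\quad\dots,\quad Z\cap E_{r-1},\quad Z\setminus(E_1\cup\dots\cup E_{r-1})\]
is a partition of $Z$ into $r$ closed sets that each meet $(g')^qA\cap(g')^{-q}A$. Applying $(g')^{-q}$, we get a partition of $B\cap(g')^{-2q}B$ into $r$ closed sets that each meet $A\cap(g')^{-2q}A$. Proposition \ref{prop:basic}(3) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
For a horseshoe scheme $H$ and $l\geq1$, set
\[\s D(H,l)=\bigl\{g\in\s U(H):(\exists n\geq l)\;s_n(g;A_H,B_H)>a_n\bigr\}.\]
This set is open by Proposition \ref{prop:basic}(1). It is dense in $\s U(H)$ by Proposition \ref{prop:unbounded}, applied with $2pm\geq l$ and $r>a_{2pm}$. So $\bigcap_l\s D(H,l)$ is comeager in $\s U(H)$, and each of its elements satisfies the conclusion of the theorem. By Proposition \ref{prop:dense} and second countability, countably many of the open sets $\s U(H)$ have dense union. So the conclusion holds on a comeager subset of $G$.
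\end{proof}

\subsection{Factors and conjugacy classes}

All that is left is to compare the upper and lower bounds.

\begin{proof}[Proof of Theorem \ref{thm:factors}]
Let $(a_n)$ be the sequence given by Proposition \ref{prop:bound} for $Y$ and $\s F$. Suppose $\pi$ is a factor map from some $F\in\s F$ onto $g\in G$. By Proposition \ref{prop:basic}(2), every frame $(A,B)$ in $X$ satisfies
\[s_n(g;A,B)\leq s_n(F;\pi\inv A,\pi\inv B)\leq a_n\]
for all large enough $n$. By Theorem \ref{thm:growth}, only a meager set of $g\in G$ has this property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:examples}, $G$ is flexible, and so $X$ is locally connected. Every conjugate of $f\in G$ is a factor of $f$. Apply Theorem \ref{thm:factors} with $Y=X$ and $\s F=\{f\}$.
\end{proof}

The same proof shows that conjugacy classes are meager in any flexible group.

\begin{proof}[Proof of Corollary \ref{cor:holder}]
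By the Arzel\`a--Ascoli theorem, the maps $F:Y\to Y$ satisfying $d(Fx,Fy)\leq j\,d(x,y)^{1/j}$ for all $x,y$ form a compact set. Every H\"older map satisfies this bound for some integer $j\geq1$. So Theorem \ref{thm:factors} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
We have $\Axn(\Delta*\Z,X)=\Axn(\Delta,X)\times\homeo(X)$. The conjugacy class of a pair $(\mathbf a,f)$ is contained in the product of $\Axn(\Delta,X)$ with the conjugacy class of $f$, and this product is meager.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cube}]
The homeomorphisms of $Q$ with dense conjugacy class form an invariant $G_\delta$ set. It is nonempty by \cite{GW}, hence comeager. A flow weakly contains every flow in the closure of its conjugacy class \cite{Thornton}, so each of these homeomorphisms weakly contains all of $\homeo(Q)$. Its factors form a meager set by Theorem \ref{thm:factors}.

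Since there is a dense conjugacy class, the topological zero-one law says that every invariant set with the Baire property is meager or comeager \cite[Theorem 8.46]{Kechris}. Applying this to preimages of rational intervals shows that a Baire measurable invariant function is constant on a comeager set. By Theorem \ref{thm:main}, countably many conjugacy classes cannot cover this set.
\end{proof}

\section{Open problems}

Our upper bound needs local connectedness, and our perturbations need the absence of local cut points. The pseudo-arc is not locally connected, but it does have a homeomorphism with dense conjugacy class \cite{BiceMalicki}.

\begin{prb}
Does the pseudo-arc have a generic homeomorphism?
\end{prb}

Theorem \ref{thm:factors} applies to any space once flexibility has been checked. We have not checked it for the higher-dimensional Menger compacta. It would be better to do without compressibility altogether.

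\begin{prb}
Is there a nondegenerate homogeneous locally connected continuum, other than the circle, whose homeomorphism group has a nonmeager conjugacy class?
\end{prb}

Corollary \ref{cor:cube} rules out a classification of generic homeomorphisms of $Q$ by real numbers. Richer invariants might still work.

\begin{prb}
Is conjugacy classifiable by countable structures on some comeager subset of $\homeo(Q)$? Or is it generically turbulent in the sense of \cite{Hjorth}?
\end{prb}

Finally, Corollary \ref{cor:free} uses a generator that can be perturbed on its own. Splitting numbers make sense for any acting group, but relations constrain the folds.

\begin{prb}
Is every conjugacy class in $\Axn(\Z^2,Q)$ meager? Is there an infinite countable group with a generic action on $Q$?
\end{prb}

\end{document}
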